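\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem*{rankr}{Cubical Rank Rigidity}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sk}{sk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\calW}{\mathcal W}
\newcommand{\calO}{\mathcal O}
\newcommand{\calP}{\mathcal P}

\title[Effective rank rigidity with and without factor systems]{Effective rank rigidity for CAT(0) cube complexes with and without factor systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

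\begin{document}

\begin{abstract}
Let $X$ be an irreducible CAT(0) cube complex satisfying a chain condition which holds for every cubulation with a factor system. We show that a finitely generated group acting essentially on $X$ contains a contracting element whose word length is bounded explicitly in terms of $X$, for every finite generating set. The action need not be free, proper or cocompact. Without the chain condition this is false: we construct a compact nonpositively curved square complex whose fundamental group has rank-one elements, yet has generating sets with arbitrarily large balls containing none. This cocompactly cubulated group is not hierarchically hyperbolic. Two effective statements survive in every complex of finite dimension $d$. A group with unbounded orbits contains a hyperbolic element of length at most $4d$, and a group acting properly is virtually abelian or has uniform exponential growth, at a rate bounded below in terms of $d$.
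\end{abstract}

\maketitle

\section{Introduction}

Caprace and Sageev proved the following alternative for cubulated groups.

\begin{rankr}[\cite{CS}]
Let an infinite group $G$ act properly and cocompactly on a CAT(0) cube complex $X$. Either the essential core of $X$ is a product of two unbounded cube complexes, or $G$ contains a rank-one element.
\end{rankr}

Hagen asked for an effective version \cite[Question 6.4]{Hagen}. Zalloum \cite[Theorem A]{Zal} proved one under two hypotheses: if $X$ has a factor system and the action is free, then in the second case there is a rank-one element of length at most $m(X)$ with respect to every finite generating set. His result extends to virtually torsion-free groups, with a constant that also depends on $G$, and he asks whether the two hypotheses can be removed. We show that freeness can be removed and that the factor system cannot.

For a set $A$ of hyperplanes, let $A^\perp$ be the set of hyperplanes crossing every member of $A$. The \emph{depth} of $X$ is the supremum of the lengths $n$ of chains $A_0^\perp\supsetneq\dots\supsetneq A_n^\perp$. Trees of any valence have depth $1$, and uniformly locally finite complexes with factor systems have finite depth (Lemma \ref{lem:depth}).

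\begin{introthm}[Effective rank rigidity]\label{thm:A}
Let $X$ be an unbounded irreducible CAT(0) cube complex of dimension $d$ and finite depth $N$. Let $G$ act essentially on $X$, and let $T$ be a finite generating set of $G$. There are a half space $k$ and an element $g\in G$ with
\[|g|_T\le 100\,dN^3\]
such that $gk\subsetneq k$ and no hyperplane crosses both $\hat k$ and $g\hat k$. In particular, $g$ is contracting.
\end{introthm}

The action may have infinite stabilizers, and $X$ may be locally infinite. For geometric actions we obtain Zalloum's theorem with arbitrary torsion, and with a constant that still depends on $X$ alone.

\begin{introcor}\label{cor:B}
Let $X$ be an unbounded CAT(0) cube complex with a factor system. There is $m=m(X)$ such that, for every group $G$ acting properly and cocompactly on $X$ and every finite generating set $T$ of $G$, exactly one of the following holds:
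\begin{enumerate}
\item the essential core of $X$ is a product of two unbounded cube complexes;
\item $G$ contains a rank-one element $g$ with $|g|_T\le m$.
\end{enumerate}
\end{introcor}

Short elements of this kind were found earlier in mapping class groups by Mangahas \cite{Man}, and in right-angled Artin groups and graph products by Kerr \cite{Kerr} and Fioravanti--Kerr \cite{FK}. For general cubulated groups they need not exist, even if the action is free and the bound is allowed to depend on the group.

\begin{introthm}[Failure of effective rank rigidity]\label{thm:C}
There is a group $\Lambda$ acting freely, cocompactly and essentially on an irreducible CAT(0) square complex with the following property. For each $n$ there is a generating set $T_n$ of $\Lambda$, with at most nine elements, such that every element of $T_n$-length at most $n$ has a positive power in a subgroup isomorphic to $\Z^2$. Thus $\Lambda$ contains rank-one elements, but none of $T_n$-length at most $n$.
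\end{introthm}

Minasyan and Osin \cite{MO} obtained a similar phenomenon in acylindrically hyperbolic groups, using large torsion balls. Our group is torsion-free and has an explicit finite presentation.

Behrstock, Hagen and Sisto asked whether every cocompactly cubulated group is a hierarchically hyperbolic group (HHG) \cite[Question A]{BHS2}. Shepherd \cite{She} constructed cubulations with no factor system, but left that question open. Theorem \ref{thm:C}, combined with Zalloum's effective rank rigidity for HHGs, answers it.

\begin{introcor}\label{cor:D}
No proper cocompact cubulation of $\Lambda$ has a factor system, and no finite index subgroup of $\Lambda$ is an HHG.
\end{introcor}

The second assertion is the only place where we use a result of \cite{Zal}. Torsion is handled in Theorem \ref{thm:A} by the next statement, which needs no hypothesis on depth.

\begin{introthm}[Effective skewering]\label{thm:E}
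Let $G$ act with unbounded orbits on a CAT(0) cube complex of dimension $d$, and let $T$ be a finite generating set of $G$. Some $g\in G$ with $|g|_T\le 4d$ skewers a hyperplane, and so has infinite order. The bound cannot be lowered below $d+1$.
\end{introthm}

Without a bound, this goes back to Sageev \cite{Sag}. Gupta, Jankiewicz and Ng \cite{GJN} found short hyperbolic elements in dimensions two and three and left higher dimensions open. Theorem \ref{thm:E} also settles the cubical case of Zalloum's question on short elements of infinite order.

\subsection{Uniform exponential growth}
Short rank-one elements are a standard route to uniform exponential growth. Theorem \ref{thm:C} closes that route for general cubulated groups, but the conclusion still holds.

\begin{introthm}\label{thm:F}
For each $d$ there is $L=L(d)$ with the following property. If $G$ acts on a CAT(0) cube complex of dimension at most $d$ and $T$ is a finite generating set of $G$, then
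\begin{enumerate}
\item two elements of $T$-length at most $L$ freely generate a free semigroup, or
\item the essential hyperplanes form a finite union of chains.
\end{enumerate}
If the action is proper, then $G$ is virtually abelian or has growth rate at least $2^{1/L}$ with respect to every finite generating set.
\end{introthm}

For square complexes this dichotomy is due to Kar and Sageev \cite{KS} for free actions, and to \cite{GJN} in general. In higher dimensions, uniform exponential growth was known under extra hypotheses, such as isolated flats \cite{GJN} or factor systems \cite{ANS}. Finite dimension is needed: Thompson's group $V$ acts properly on a CAT(0) cube complex and has non-uniform exponential growth \cite{SS}.

\subsection{Summary of the proofs}
If no short element skewers, then each hyperplane in an infinite orbit has exactly one side that a short element flips. These sides form an invariant orientation, which forces the orbits of vertices to be bounded. This gives Theorem \ref{thm:E}, and is a quantitative form of the flipping and double skewering arguments of \cite{CS}.

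For Theorem \ref{thm:A} we use a version of the Behrstock inequality \cite{Beh} to find short elements that push one half space into itself and generate a subgroup of finite index. Finite depth then lets us multiply them so as to eliminate all common transversals. The stabilization arguments used here are in the spirit of \cite{EMO,ANS,Zal}.

The group $\Lambda$ contains a free subgroup $\langle a,b\rangle$, and its presentation simulates two counters of arbitrarily large period. The remaining generators in $T_n$ commute with a word in $a,b$ that returns the counters to their initial position, unless the word passes through one exceptional position. Short periodic words avoid that position. A single word passing through it suffices to generate all of $\Lambda$.

Theorem \ref{thm:F} combines Theorem \ref{thm:E} with a strengthening of a lemma of Jankiewicz \cite{Jan} on pairs of hyperbolic isometries.

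\subsection{Questions}
We do not know the optimal bound in Theorem \ref{thm:A}. Is it linear in $N$? For proper cocompact actions, can the free semigroup in Theorem \ref{thm:F} be replaced by a free group? Our arguments are cubical, and do not address HHGs that are not virtually torsion-free.

\section{CAT(0) cube complexes}

Throughout, $X$ is a CAT(0) cube complex of dimension at most $d$, and $G$ acts on $X$ by cubical automorphisms, possibly with inversions. We fix a finite generating set $T$ and write $B_r$ for the set of elements of length at most $r$ in $T\cup T^{-1}$.

A half space $h$ is regarded as a set of vertices. Its complement is $h^*$, its hyperplane is $\hat h$, and $\calW$ is the set of all hyperplanes. The \emph{carrier} of $\hat h$ is the set of endpoints of edges dual to $\hat h$. Half spaces and carriers span connected subgraphs. Two hyperplanes \emph{cross} if all four intersections of their half spaces are nonempty. For distinct hyperplanes, this holds exactly when the carrier of one meets both sides of the other. A \emph{chain} is a set of hyperplanes bounding pairwise nested half spaces. We use three standard facts (see \cite[Section 2]{CS}).
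\begin{itemize}
\item[(H1)] Finitely many hyperplanes separate any two vertices, and at most $d$ hyperplanes pairwise cross.
\item[(H2)] If the carriers of $\hat k$ and $\hat k'$ lie on opposite sides of $\hat h$, then every hyperplane crossing $\hat k$ and $\hat k'$ crosses $\hat h$.
\item[(H3)] $X$ is \emph{reducible}, that is, a nontrivial product, if and only if $\calW$ can be partitioned into two nonempty sets such that each member of one crosses each member of the other.
\end{itemize}

\begin{definition}[flip, skewer]
An automorphism $g$ \emph{flips} $h$ if $gh\subsetneq h^*$. It \emph{skewers} $\hat h$ if $gh\subsetneq h$ or $gh^*\subsetneq h^*$. A hyperplane is \emph{essential} if some element of $G$ skewers it, and the action is \emph{essential} if every hyperplane is.
\end{definition}

By \cite[Proposition 3.2]{CS}, this agrees with the usual notion of an essential action. If $g\hat h$ neither equals nor crosses $\hat h$, then $g$ skewers $\hat h$ or flips one of $h,h^*$. If $f$ flips $h$ and $f'$ flips $h^*$, then $f'f$ skewers $\hat h$. If $gh\subsetneq h$, then by (H1) the sets $g^nh$, $n\in\Z$, have empty intersection and cover all vertices.

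\begin{theorem}[{\cite[Lemma 6.2, Proposition 3.5, Theorem 6.3]{CS}}]\label{thm:CS}
\leavevmode
\begin{enumerate}
\item If $gk\subsetneq k$ and $\{\hat k,g\hat k\}^\perp=\emptyset$, then $g$ has a contracting axis.
\item If $G$ acts properly and cocompactly and $X$ is unbounded then, after cubical subdivision, $X$ contains an invariant convex subcomplex on which $G$ acts essentially, the \emph{essential core}.
\item If $G$ acts properly, cocompactly and essentially, and $X$ is unbounded and irreducible, then some element of $G$ has a contracting axis.
\end{enumerate}
\end{theorem}

We call an element with a contracting axis \emph{contracting} or \emph{rank-one}. For proper cocompact actions these are the Morse elements of $G$ \cite{ChS}. By the flat torus theorem, such an element has no positive power in a subgroup isomorphic to $\Z^2$.

\subsection{Depth}
Call a set of the form $A^\perp$ \emph{closed}. Both $\calW$ and $\emptyset$ are closed, and intersections and translates of closed sets are closed. Closed sets describe the hyperclosure of Hagen and Susse \cite{HS} in terms of hyperplanes.

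A factor system \cite[Definition 8.1]{BHS1} is in particular a family $\mathfrak F$ of convex subcomplexes, containing $X$ and every combinatorial hyperplane that is not a point, for which there are constants $\Delta$ and $\xi\geq1$ as follows. Each vertex lies in at most $\Delta$ members, and the projection of one member to another is a member or has diameter less than $\xi$.

\begin{lemma}\label{lem:depth}
Depth is unchanged by cubical subdivision and does not increase on passing to a convex subcomplex. A uniformly locally finite complex with a factor system has finite depth.
\end{lemma}

\begin{proof}
Subdivision replaces each hyperplane by two parallel copies and preserves crossing, so it does not change the poset of closed sets. In a chain $A_0^\perp\supsetneq\dots\supsetneq A_n^\perp$ we may assume that the $A_i$ increase. Hyperplanes of a convex subcomplex cross there if and only if they cross in $X$, so such a chain in the subcomplex gives one in $X$.

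For the last claim, take such a chain in $X$. For $i\ge1$ choose $\hat h_i\in A_i$ failing to cross some member of $A_{i-1}^\perp$. Then the sets $\{\hat h_1,\dots,\hat h_i\}^\perp$ strictly decrease. Put $F_0=X$, and let $F_i$ be the projection to $F_{i-1}$ of a combinatorial hyperplane parallel to $\hat h_i$. A hyperplane meets the projection of one convex subcomplex to another exactly when it meets both \cite[Section 2]{BHS1}. So the hyperplanes meeting $F_i$ are the members of $\{\hat h_1,\dots,\hat h_i\}^\perp$, and $F_0\supsetneq\dots\supsetneq F_n$. By induction, each $F_i$ of diameter at least $\xi$ lies in $\mathfrak F$. These share a vertex, so there are at most $\Delta$ of them. The other $F_i$ have a bounded number of vertices. Hence $n$ is bounded.
\end{proof}

\section{Flipping and skewering half spaces}

\begin{lemma}\label{lem:index}
For each hyperplane $\hat h$, the set
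\[S(\hat h)=\{u\in B_{2d-1}: u\hat h\text{ does not cross }\hat h\}\]
generates a subgroup of index at most $d$ in $G$.
\end{lemma}

\begin{proof}
Suppose the subgroup $H$ it generates has larger index. The sets $B_iH/H$ strictly increase until they exhaust $G/H$, so there are $u_i\in B_i$, for $0\le i\le d$, lying in distinct left cosets. For $i\ne j$, the element $u_i^{-1}u_j$ lies in $B_{2d-1}\setminus H$. Hence the $d+1$ hyperplanes $u_i\hat h$ pairwise cross, contradicting (H1).
\end{proof}

\begin{proposition}\label{prop:skewer}
Let $\calO$ be a $G$-orbit of hyperplanes and $x$ a vertex. Either an element of $B_{4d}$ skewers a member of $\calO$, or the number of members of $\calO$ separating $x$ from $gx$ is bounded independently of $g\in G$. In the second case no member of $\calO$ is essential.
\end{proposition}

\begin{proof}
If $g$ skewers $\hat h$, the number of translates of $\hat h$ separating $x$ from $g^nx$ is unbounded. This proves the last claim. Now assume that $\calO$ is infinite and that no element of $B_{4d}$ skewers a member of $\calO$. Put $r=2d-1$, and call a half space bounded by a member of $\calO$ \emph{small} if an element of $B_r$ flips it.

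Let $\hat h\in\calO$. Its stabilizer has infinite index, so by Lemma \ref{lem:index} some $u\in B_r$ moves $\hat h$ to a different hyperplane not crossing $\hat h$. Since $u$ does not skewer $\hat h$, one side of $\hat h$ is small. If $h$ is small, then no element of $B_{r+2}$ flips $h^*$, as otherwise a product of length at most $2r+2=4d$ would skewer $\hat h$. It follows that $th^*$ is not small for any $t\in B_1$. Thus each member of $\calO$ has exactly one small side, and the set of small half spaces is $G$-invariant.

If a small half space $h$ contains $x$ and is flipped by $f\in B_r$, then $\hat h$ separates $x$ from $fx$. As $B_r$ is finite, the number $D$ of small half spaces containing $x$ is finite. By invariance, each $gx$ also lies in exactly $D$ of them. The small side of a hyperplane separating $x$ from $gx$ contains one of these two vertices, so at most $2D$ members of $\calO$ separate them.
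\end{proof}

A hyperplane separating two points of $Gx$ is a translate of one separating $x$ from $tx$ for some $t\in T$. Hence:
\begin{equation}\label{eq:finite}
\text{the hyperplanes separating points of $Gx$ form finitely many orbits.}
\end{equation}
These include all the essential hyperplanes.

\section{Skewering in complexes of finite depth}

In this section $X$ has depth $N<\infty$. Products of elements are allowed to be empty.

\begin{lemma}\label{lem:noether}
\leavevmode
\begin{enumerate}
\item If $Z$ is closed, $g\in\Aut(X)$ and $gZ\subseteq Z$, then $gZ=Z$.
\item Let $\Sigma\subseteq\Aut(X)$. A hyperplane that crosses $w\hat k$ for every product $w$ of at most $N-1$ elements of $\Sigma$ lies in $(\langle\Sigma\rangle\hat k)^\perp$.
\end{enumerate}
In particular, a hyperplane crossing $N$ consecutive terms of $(g^n\hat k)_{n\in\Z}$ crosses all of them.
\end{lemma}

\begin{proof}
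If (1) failed, the sets $g^nZ$ would decrease forever. For (2), let $Z_j$ be the set of hyperplanes crossing $w\hat k$ for all products $w$ of at most $j$ elements of $\Sigma$. Then $\calW\supsetneq Z_0\supseteq Z_1\supseteq\cdots$, so $Z_j=Z_{j+1}$ for some $j\le N-1$. For $s\in\Sigma$ we have $Z_j=Z_{j+1}\subseteq sZ_j$. By (1), $Z_j$ is $\langle\Sigma\rangle$-invariant, and so $Z_{N-1}\subseteq Z_j\subseteq(\langle\Sigma\rangle\hat k)^\perp$.
\end{proof}

\begin{lemma}\label{lem:notransversal}
Suppose that $X$ is irreducible and the action is essential. If $H\le G$ has finite index, then $(H\hat k)^\perp=\emptyset$ for every hyperplane $\hat k$.
\end{lemma}

\begin{proof}
Put $A=H\hat k$ and suppose $A^\perp\neq\emptyset$. The sets $A^\perp$ and $A^{\perp\perp}\supseteq A$ are disjoint, and each member of one crosses each member of the other. By (H3), some hyperplane $\hat h$ lies in neither. So there are $\hat k'\in A$ and $\hat p\in A^\perp$, both distinct from $\hat h$ and not crossing it. Since they cross each other, they lie on the same side $h$ of $\hat h$.

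Choose $g\in H$ with $gh\subsetneq h$. For every $n$, the hyperplane $\hat p$ crosses $g^n\hat k'$, which lies in $g^nh$. For large $n$, a fixed edge dual to $\hat p$ lies outside $g^nh$. Thus $\hat p$ crosses $g^n\hat h$ for all large $n$. By Lemma \ref{lem:noether} it crosses $\hat h$, a contradiction.
\end{proof}

Fix $a\in G$ and a half space $h$ with $ah\subsetneq h$. Put
\[h_n=a^nh,\qquad C=\{\hat h_n:n\in\Z\},\qquad P=C^\perp,\qquad \pi(x)=\max\{n:x\in h_n\}.\]
Then $\pi(ax)=\pi(x)+1$, and $\pi$ changes by at most $1$ along an edge. Call $u\in G$ \emph{transverse} if $uP\neq P$ and $uC\not\subseteq P$. The second condition says that some member of $uC$ fails to cross some member of $C$, so the inverse of a transverse element is transverse. Put $K=3N$.

\begin{lemma}[Behrstock inequality]\label{lem:behrstock}
There are integers $c(u)$, one for each transverse $u$, such that for every vertex $x$,
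\[|\pi(x)-c(u^{-1})|>K\quad\Longrightarrow\quad|\pi(ux)-c(u)|\le K.\]
\end{lemma}

\begin{proof}
For a hyperplane $\hat k\notin P$, let $J(\hat k)$ be the image of its carrier under $\pi$. This is an interval of integers. If it contains $n-1$ and $n$, then $\hat k$ equals or crosses $\hat h_n$. So $J(\hat k)$ has diameter at most $N$, by Lemma \ref{lem:noether}.

Let $\hat k,\hat k'\in uC\setminus P$. If $J(\hat k)$ and $J(\hat k')$ were at distance at least $N$, then $N$ consecutive members of $C$ would separate the two carriers. By (H2), every member of $uP$ would cross these $N$ hyperplanes. Lemma \ref{lem:noether} would give $uP\subseteq P$ and then $uP=P$, which is false. Choose $c(u)$ in $J(\hat k)$ for some $\hat k\in uC\setminus P$. We have shown that $|\pi-c(u)|<K$ on the carrier of every member of $uC\setminus P$.

Suppose the implication fails at $x$. One of the half spaces $\{\pi>c(u)+K\}$ and $\{\pi<c(u)-K\}$ contains $ux$; call it $k$. It is bounded by a member of $C$ and misses the carrier of each member of $uC\setminus P$. Applying the same reasoning to $u^{-1}$ and $x$, and translating by $u$, we get a half space $k'\ni ux$ that is bounded by a member of $uC$ and misses the carrier of each member of $C\setminus uP$.

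Since $uC\setminus P$ is nonempty, $\hat k$ fails to cross some member of $uC$, so $\hat k\in C\setminus uP$. Likewise $\hat k'\in uC\setminus P$. Now $k$ is connected, meets $k'$, and misses the carrier of $\hat k'$. Hence $k\subseteq k'$. This is absurd, because $k$ meets the carrier of $\hat k$ and $k'$ does not.
\end{proof}

\begin{proposition}\label{prop:semigroup}
Suppose that $X$ is unbounded and irreducible and the action is essential. There are a half space $k$ and a nonempty set $\Sigma\subseteq B_{96dN}$ such that $wk\subsetneq k$ for all $w\in\Sigma$, and $(\langle\Sigma\rangle\hat k)^\perp=\emptyset$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:skewer} we may take $a\in B_{4d}$ above. Let $S=S(\hat h)$ and $H=\langle S\rangle$, which has finite index by Lemma \ref{lem:index}. Each $v\in S$ satisfies $vC\not\subseteq P$, so it is transverse or preserves $P$.

If all of $S$ preserves $P$, then $P\subseteq(H\hat h)^\perp$, which is empty by Lemma \ref{lem:notransversal}. In this case take $k=h$ and $\Sigma=\{a\}$.

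Otherwise, fix a transverse $u\in S$. If $vP=P$, then $vu$ is transverse. Replacing each such $v\in S$ by $vu$ gives a generating set $S'\subseteq B_{4d}$ of $H$ that contains $u$ and consists of transverse elements. For $v\in S'$ choose $i(v),j(v)\in\{\pm(2K+1)\}$ with
\[|c(u)+i(v)-c(v^{-1})|>2K,\qquad |c(v)+j(v)-c(u)|>2K.\]
Let $k=\{\pi>c(u^{-1})+K\}$, and let $\Sigma$ consist of the elements
\[a,\qquad a^{2K+2}u^{-1}a^{j}u\quad(j=2K+1,\,2K+2),\qquad a^{2K+2}u^{-1}a^{j(v)}va^{i(v)}u\quad(v\in S').\]
Their lengths are at most $4d(6K+4)+8d\le96dN$.

Let $x\in k$. We apply Lemma \ref{lem:behrstock} to $u$, $v$ and $u^{-1}$ in turn. The choice of exponents ensures its hypothesis each time, and the values of $\pi$ at
\[ux,\qquad va^{i(v)}ux,\qquad u^{-1}a^{j(v)}va^{i(v)}ux\]
are within $K$ of $c(u)$, $c(v)$ and $c(u^{-1})$ respectively. Applying $a^{2K+2}$ to the last vertex gives a vertex of $ak$. So the elements of the third kind map $k$ into $ak\subsetneq k$. The same argument, with the middle step omitted, applies to those of the second kind.

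Finally, $\langle\Sigma\rangle$ contains $a$, hence $u^{-1}au$, hence $u^{-1}vu$ for each $v\in S'$. So it contains $u^{-1}Hu=H$, and Lemma \ref{lem:notransversal} applies.
\end{proof}

\section{A square complex with no short rank-one elements}\label{sec:example}

We now define $\Lambda$. The indices $\lambda,\mu,\beta$ range over $\F_3$. The \emph{vertical} generators are $a_{\lambda\mu}$, $b_\mu$ and $y$. The \emph{horizontal} generators are the members of
\[\calP=\{p_\beta,q_\beta:\beta\in\F_3\}\qquad\text{and}\qquad R=\{\rho\}\cup\{\sigma_s:s\in\calP\}.\]
Call a vertical generator \emph{plain} if it is neither $a_{11}$ nor $y$. The relations are
\begin{align}
a_{\lambda\mu}\,p_{\beta+\lambda}&=p_\beta\,a_{\lambda-\beta,\mu}, & b_\mu\,p_\beta&=p_\beta\,b_\mu,\tag{R1}\\
a_{\lambda\mu}\,q_{\beta+\mu}&=q_\beta\,a_{\lambda,\mu-\beta}, & b_\mu\,q_{\beta+\mu}&=q_\beta\,b_{\mu-\beta},\tag{R2}\\
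v\,r&=r\,v &&(v\text{ plain},\ r\in R),\tag{R3}\\
a_{11}\,\rho&=\rho\,y, & y\,s&=\sigma_s\,y\quad(s\in\calP).\tag{R4}
\end{align}
The first two families are modelled on a linear bireversible automaton over $\F_3$; compare \cite{BDR}. As in the examples of Wise \cite{Wise} and Shepherd \cite{She}, they produce periodic behaviour of unbounded period. We write $a=a_{00}$ and $b=b_0$.

\begin{lemma}\label{lem:npc}
The universal cover of the presentation complex is an irreducible CAT(0) square complex on which $\Lambda$ acts essentially.
\end{lemma}

\begin{proof}
Each relation has the form $vt'=tv'$ with $v,v'$ vertical and $t,t'$ horizontal. So the link of the unique vertex is bipartite. It has no multiple edges provided that each of the pairs $(v,t)$, $(v,t')$, $(v',t)$, $(v',t')$ determines the relation. For (R1) and (R2) this holds because either of $\lambda,\lambda-\beta$ together with either of $\beta,\beta+\lambda$ determines $\lambda$ and $\beta$ in $\F_3$. A pair of letters occurring together in a relation from (R3) or (R4) occurs together in no other relation. Hence the link has girth at least $4$, and the universal cover is CAT(0).

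No square involves both $a_{11}$ and $\sigma_s$. So the link is not complete bipartite, hence not a join, and the universal cover is irreducible. The two ends of a generator lie in the same part of the link, so each generator is a closed local geodesic. Hyperplanes dual to consecutive edges of a lift do not cross, as these edges are both vertical or both horizontal. Thus every hyperplane is skewered by a conjugate of a generator.
\end{proof}

Let $M\geq3$ be a power of $3$. Let $\Gamma$ be the graph with vertex set $(\Z/M)^2$ which has, at each vertex $(i,j)$, an $a$-edge to $(i+1,j+1)$ and a $b$-edge to $(i,j+1)$. A word in $a^{\pm1},b^{\pm1}$ can be read as a path from any vertex, and the $M$th power of any word is read as a closed path. For functions $\phi,\psi\colon\Z/M\to\F_3$, let $c_{\phi,\psi}$ be the labelling which gives the $a$-edge at $(i,j)$ the label $a_{\phi(i)\psi(j)}$ and the $b$-edge at $(i,j)$ the label $b_{\psi(j)}$.

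Call two labellings $c,c'$ \emph{equivalent} if there is a map $W\colon(\Z/M)^2\to\langle\calP\rangle$ with
\[c(\varepsilon)\,W(o')=W(o)\,c'(\varepsilon)\]
for every edge $\varepsilon$ from $o$ to $o'$. Taking pointwise products and inverses shows that this is an equivalence relation.

\begin{lemma}\label{lem:gauge}
Every $c_{\phi,\psi}$ is equivalent to $c_{0,0}$.
\end{lemma}

\begin{proof}
Let $D$ be the operator $D\chi(i)=\chi(i+1)-\chi(i)$ on functions $\Z/M\to\F_3$. By (R1), the map $W(i,j)=p_{\chi(i)}$ shows that $c_{D\chi,\psi}$ is equivalent to $c_{D\chi-\chi,\psi}$. Since $M$ is a power of $3$, we have $D^M=0$. Hence $D-1$ is invertible and $D'=D(D-1)^{-1}$ is nilpotent. Taking $\chi=(D-1)^{-1}\phi$ shows that $c_{\phi,\psi}$ is equivalent to $c_{D'\phi,\psi}$, and by iteration to $c_{0,\psi}$. The same argument with (R2) and $W(i,j)=q_{\chi(j)}$ replaces $\psi$ by $0$.
\end{proof}

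Let $\delta$ be the indicator function of $0$ and put $c=c_{\delta,\delta}$. The $a$-edge $\varepsilon_0$ at $(0,0)$ has label $a_{11}$, and all other edges have plain labels. Fix a map $W$ giving an equivalence from $c_{0,0}$ to $c$. If a word $f$ in $a^{\pm1},b^{\pm1}$ is read as a path $\gamma$ from $o$ to $o'$, then
\begin{equation}\label{eq:path}
f\,W(o')=W(o)\,c(\gamma).
\end{equation}
For $r\in R$ put $r_o=W(o)\,r\,W(o)^{-1}$. By \eqref{eq:path} and (R3),
\begin{equation}\label{eq:transport}
f\,r_{o'}f^{-1}=r_o\qquad\text{whenever $\gamma$ avoids $\varepsilon_0$.}
\end{equation}
Define $T(o)=\{a,b\}\cup\{r_o:r\in R\}$, a set with at most nine elements.

\begin{lemma}\label{lem:generates}
For each vertex $o$, the set $T(o)$ generates $\Lambda$.
\end{lemma}

\begin{proof}
The graph $\Gamma\setminus\varepsilon_0$ is connected, so by \eqref{eq:transport} the subgroup $\langle T(o)\rangle$ does not depend on $o$. Take $o=(1,1)$ and put $H=W(o)^{-1}\langle T(o)\rangle W(o)$. This group contains $R$. Applying \eqref{eq:path} to $f=a^M$ shows that it contains $a^{M-1}a_{11}$. By (R3) and (R4) it then contains
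\[\rho^{-1}(a^{M-1}a_{11})\rho=a^{M-1}y\qquad\text{and}\qquad(a^{M-1}y)^{-1}\sigma_s(a^{M-1}y)=s\]
for every $s\in\calP$. Hence $W(o)\in H$, and so $H=\langle T(o)\rangle$. Thus $H$ contains $a$, $b$ and all horizontal generators. The relations
\[a_{-\beta,\mu}=p_\beta^{-1}a_{0\mu}p_\beta,\quad a_{\lambda,-\beta}=q_\beta^{-1}a_{\lambda0}q_\beta,\quad b_{-\beta}=q_\beta^{-1}b_0q_\beta,\quad y=\rho^{-1}a_{11}\rho\]
supply the remaining generators.
\end{proof}

\begin{proposition}\label{prop:flats}
Let $n\ge1$, $\ell=3n$ and $M>\ell\,5^\ell$. There is a vertex $o$ such that every element of $T(o)$-length at most $n$ has a positive power in a subgroup isomorphic to $\Z^2$.
\end{proposition}

\begin{proof}
There are at most $5^\ell$ words $f$ of length at most $\ell$ in $a^{\pm1},b^{\pm1}$. For each of them, the closed paths reading $f^M$ from the various vertices are translates of one another and have at most $\ell M$ vertices. So at most $\ell M$ of these paths meet $(0,0)$. Since $5^\ell\ell M<M^2$, there is a vertex $o$ from which all these closed paths avoid $(0,0)$. By \eqref{eq:transport},
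\begin{equation}\label{eq:commute}
f^M\text{ commutes with }r_o\text{ for all $r\in R$ and all words $f$ of length at most }\ell.
\end{equation}

Let $g$ have $T(o)$-length at most $n$. Moving the letters $a^{\pm1},b^{\pm1}$ to the right, write
\[g=(u_1t_1u_1^{-1})\cdots(u_jt_ju_j^{-1})\,f,\]
where each $t_i$ is some $r_o^{\pm1}$, and $f$ and the $u_i$ are words of length at most $n$ in $a^{\pm1},b^{\pm1}$. Put $w=f$ if $f$ is nontrivial in the free group $F(a,b)$, and $w=a$ otherwise. Applying \eqref{eq:commute} to the words $u_i^{-1}wu_i$ shows that $w^M$ commutes with each $u_it_iu_i^{-1}$. It also commutes with $f$, and therefore with $g$.

By \eqref{eq:commute}, $w^M$ commutes with $\rho_o$ as well. There is a homomorphism $\Lambda\to F(a,b)$ sending $a_{\lambda\mu},y\mapsto a$ and $b_\mu\mapsto b$ and killing the horizontal generators. There is another, $\Lambda\to\Z$, sending the horizontal generators to $1$ and the vertical ones to $0$. Together they show that $\langle w^M,\rho_o\rangle\cong\Z^2$.

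The group $\Lambda$ is torsion-free by Lemma \ref{lem:npc}, so $\langle g,w^M\rangle$ is isomorphic to $\Z^2$ or to $\Z$. In the second case a positive power of $g$ lies in $\langle w^M,\rho_o\rangle$.
\end{proof}

\section{Pairs of hyperbolic isometries}

We return to an arbitrary complex $X$ of dimension at most $d$. Let $\sk(g)$ be the set of hyperplanes skewered by some positive power of $g$. By Haglund's theorem \cite{Hgl}, after cubical subdivision every automorphism fixes a vertex or translates along a combinatorial geodesic, its \emph{axis}. Subdivision does not affect the statements below.

In the first case $\sk(g)$ is empty. In the second, $\sk(g)$ is the set of hyperplanes meeting the axis, and $g^{d!}$ skewers each of them. Indeed, if $h$ contains the forward end of the axis but not the backward end, then two of the distinct hyperplanes $\hat h,g\hat h,\dots,g^d\hat h$ do not cross, and this forces $g^ih\subsetneq h$ for some $1\le i\le d$. In particular, $\sk(g)$ is a finite union of chains.

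A \emph{fork} at a half space $k$ is a pair $(u,v)$ of automorphisms such that $uk$ and $vk$ are disjoint subsets of $k$. By ping-pong, a fork freely generates a free semigroup.

\begin{lemma}\label{lem:stabilize}
Let $A\subseteq\calW$ and $\Sigma\subseteq\Aut(X)$. Let $U_j$ be the union of the sets $uA$ over all products $u$ of at most $j$ elements of $\Sigma$. Suppose that $uA\subseteq u'A\cup(u'A)^\perp$ for all products $u,u'$ of at most $d$ elements of $\Sigma$. Then $U_j\subseteq U_d$ for every $j$.
\end{lemma}

\begin{proof}
Assume $A\neq\emptyset$. For $j<d$, each member of $U_{j+1}\setminus U_j$ crosses every member of $U_j$. By (H1), it follows that $U_j=U_{j+1}$ for some $j<d$. Then $sU_j\subseteq U_j$ for all $s\in\Sigma$.
\end{proof}

Steps 1--3 of the next proof follow the approach of \cite{KS} and \cite[Lemma 4.2]{Jan}. The latter leaves the alternative that certain powers stabilize a hyperplane. Step 4 removes that alternative.

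\begin{proposition}\label{prop:pair}
There is a constant $\ell_d$, depending only on $d$, with the following property. Let $a,b\in\Aut(X)$, and suppose that no two words of length at most $\ell_d$ in $a^{\pm1},b^{\pm1}$ freely generate a free semigroup. Then
\[\sk(a)\subseteq\sk(b)\cup\sk(b)^\perp.\]
\end{proposition}

\begin{proof}
We induct on $d$, the case $d=0$ being trivial. Every word used below has length bounded in terms of $d$ and $\ell_{d-1}$, and we take $\ell_d$ to be such a bound. We may assume that $b$ has an axis $\gamma$. Replacing $a,b$ by their $d!$th powers, we may assume that they skewer all members of $\sk(a)$ and $\sk(b)$ respectively.

Let $Q$ be the Ramsey number $R(3,d+1)$ and put $E=Q!$. If $c$ is a power of $b$ and the half space $k$ misses $\gamma$, then
\begin{equation}\label{eq:ramsey}
c^Ek=k,\quad\text{or}\quad k,\ c^ik,\ c^jk\text{ are pairwise disjoint for some }0<i<j<Q.
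\end{equation}
To see this, note that if $c^Ek\neq k$, then $k,ck,\dots,c^{Q-1}k$ are distinct. No two are nested, since $\hat k\notin\sk(b)$, and their complements all contain $\gamma$. So any two are disjoint or have crossing hyperplanes, and Ramsey's theorem applies.

Let $\hat h\in\sk(a)\setminus\sk(b)$, where $h$ is the side missing $\gamma$. After inverting $a$ if necessary, $ah\subsetneq h$. Index the translates of $h$ under $\langle a\rangle$ so that $h_{n+1}=ah_n$, $h_1$ misses $\gamma$, and $h_0$ meets $\gamma$. We show that $\hat h_n\in\sk(b)^\perp$ for every $n$.

\smallskip\noindent\emph{Step 1: $\gamma\subseteq h_0$.}
Otherwise $\hat h_0\in\sk(b)$, and after inverting $b$ if necessary we have $bh_0\subsetneq h_0$. If $b^Eh_1=h_1$, then $h_1\subseteq\bigcap_nb^{En}h_0=\emptyset$, which is absurd. So by \eqref{eq:ramsey} some $(a,b^ia)$ with $0<i<Q$ is a fork at $h_0$, a contradiction.

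\smallskip\noindent\emph{Step 2: $b^E$ preserves $h_0$ or $h_1$.}
Suppose not. By \eqref{eq:ramsey} for $h_1$, some $f=a^{-1}b^ia$ with $0<i<Q$ maps $h_0$ into $h_0^*$. By \eqref{eq:ramsey} for $h_0^*$, there are $0<j<j'<Q$ such that $b^jh_0^*$ and $b^{j'}h_0^*$ are disjoint subsets of $h_0$. Then $(b^jf,b^{j'}f)$ is a fork at $h_0$, a contradiction.

\smallskip\noindent\emph{Step 3: $z=b^{E^{d+2}}$ preserves $h_n$ for $|n|\le d$.}
Let $c=b^{E^j}$, with $j\le d+1$, preserve $h_n$. If $n\ge0$, then $c^E$ preserves $h_{n+1}$, since otherwise \eqref{eq:ramsey} gives a fork $(a,c^ia)$ at $h_n$. If $n\le1$, then $c^E$ preserves $h_{n-1}$, since otherwise we get a fork $(a^{-1},c^ia^{-1})$ at $h_n^*$. Starting from Step 2, each index $|n|\le d$ is reached in at most $d+1$ such moves.

\smallskip\noindent\emph{Step 4.}
For $|j|\le d$, the element $z_j=a^{-j}za^j$ preserves $h_0$. Its skewer set $a^{-j}\sk(b)$ lies in $\{\hat h_0\}^\perp$, because each member separates two $\langle z_j\rangle$-translates of an edge dual to $\hat h_0$. The hyperplane $\hat h_0$ is a CAT(0) cube complex of dimension at most $d-1$. Its hyperplanes correspond to the members of $\{\hat h_0\}^\perp$, with the same nesting and crossing relations. The inductive hypothesis, applied to $z_i,z_j$ acting on $\hat h_0$, gives
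\[a^{-i}\sk(b)\subseteq a^{-j}\sk(b)\cup\big(a^{-j}\sk(b)\big)^\perp\qquad(|i|,|j|\le d).\]
Apply Lemma \ref{lem:stabilize} to $A=\sk(b)$, with $\Sigma=\{a\}$ and with $\Sigma=\{a^{-1}\}$. We obtain $a^{-n}\sk(b)\subseteq\{\hat h_0\}^\perp$ for every $n\in\Z$. That is, $\hat h_n\in\sk(b)^\perp$.
\end{proof}

\section{Consequences: main results}

\subsection{Effective skewering}

\begin{proof}[Proof of Theorem \ref{thm:E}]
If no element of $B_{4d}$ skewers a hyperplane, then Proposition \ref{prop:skewer} and \eqref{eq:finite} show that the orbit of a vertex is bounded.

For the lower bound, take the reflections of $\mathbb R^d$ in the $d+1$ faces of the simplex $0\le x_1\le\dots\le x_d\le\frac12$. They preserve the standard cubulation and generate a group with unbounded orbits. Any $d$ of them fix a point, so every element of length at most $d$ has finite order.
\end{proof}

\subsection{Effective rank rigidity}

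\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $k$ and $\Sigma$ from Proposition \ref{prop:semigroup}. We construct elements $g_i$ with $g_ik\subsetneq k$, and write $Z_i=\{\hat k,g_i\hat k\}^\perp$. Let $g_1$ be any element of $\Sigma$. Suppose $g_i$ is defined and $Z_i$ contains a hyperplane $\hat p$. Since $(\langle\Sigma\rangle\hat k)^\perp=\emptyset$, Lemma \ref{lem:noether} gives a product $w$ of at most $N-1$ elements of $\Sigma$ such that $g_i^{-1}\hat p$ does not cross $w\hat k$. This product is not empty, as $g_i^{-1}\hat p$ crosses $\hat k$.

Put $g_{i+1}=g_iw$. Then $g_{i+1}k\subsetneq g_ik\subsetneq k$, so $Z_{i+1}\subseteq Z_i$ by (H2), and $\hat p\notin Z_{i+1}$. Thus $\calW\supsetneq Z_1\supsetneq Z_2\supsetneq\cdots$, and $Z_i=\emptyset$ for some $i\le N$. The element $g=g_i$ is a product of at most $N^2$ elements of $\Sigma$, so $|g|_T\le96dN^3$. It is contracting by Theorem \ref{thm:CS}(1).
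\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
If $X$ admits a proper cocompact action, it is uniformly locally finite. So it has finite dimension $d$ and, by Lemma \ref{lem:depth}, finite depth $N$. Put $m=100dN^3$. The essential core $Y$ has dimension at most $d$ and depth at most $N$. If $Y$ is reducible, its factors are essential and hence unbounded, and $G$ has no Morse element. Otherwise Theorem \ref{thm:A} gives an element of length at most $m$ that is contracting on $Y$. As $G$ acts properly and cocompactly on both $Y$ and $X$, this element is Morse, and so is rank-one on $X$.
\end{proof}

\subsection{Failure of effective rank rigidity}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Lemma \ref{lem:npc} provides the action, and $\Lambda$ has rank-one elements by Theorem \ref{thm:CS}(3). Take $T_n=T(o)$ with $M$ and $o$ as in Proposition \ref{prop:flats}. This set generates $\Lambda$ by Lemma \ref{lem:generates}.
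\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
The group $\Lambda$ has Morse elements, but none of $T_n$-length at most $n$. By Corollary \ref{cor:B}, no proper cocompact cubulation of $\Lambda$ has a factor system.

By \cite[Theorem E]{Zal}, a torsion-free HHG that contains a Morse element has a constant $m$ such that every finite generating set admits a Morse element of length less than $m$. Suppose that a subgroup $H\le\Lambda$ of finite index $j$ is an HHG. It is torsion-free and contains a Morse element, so it has such a constant $m$. For each $n$, it is generated by elements of $T_n$-length at most $2j-1$ \cite[Lemma 3.4]{SW}. So $\Lambda$ has a Morse element of $T_n$-length less than $(2j-1)m$. For $n\ge(2j-1)m$ this contradicts Theorem \ref{thm:C}.
\end{proof}

\subsection{Uniform exponential growth}

\begin{proof}[Proof of Theorem \ref{thm:F}]
Put $L=6d\,\ell_d$ and suppose that (1) fails. Let $\calO$ be an orbit of essential hyperplanes. By Proposition \ref{prop:skewer}, there is $a\in B_{4d}$ such that $\sk(a)$ meets $\calO$. For $u,u'\in B_d$, the elements $uau^{-1}$ and $u'au'^{-1}$ have length at most $6d$. So Proposition \ref{prop:pair} gives
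\[u\sk(a)\subseteq u'\sk(a)\cup(u'\sk(a))^\perp.\]
By Lemma \ref{lem:stabilize} with $\Sigma=B_1$, the orbit $\calO$ is contained in $\bigcup_{u\in B_d}u\sk(a)$, which is a finite union of chains. By \eqref{eq:finite} there are only finitely many such orbits, so (2) holds.

Now let the action be proper. In case (1) the growth rate is at least $2^{1/L}$. In case (2), fix a vertex $x$ and let $G_0$ be the subgroup of those $g$ for which no essential hyperplane separates $x$ from $gx$. By Proposition \ref{prop:skewer} and \eqref{eq:finite}, the orbit $G_0x$ is bounded. So $G_0$ fixes a point and is finite.

The coset $gG_0$ is determined by the set of essential hyperplanes separating $x$ from $gx$. For $g\in B_r$ this set has $O(r)$ members, and it meets each of the finitely many chains in an interval beginning at the position of $x$. There are $O(r)$ possibilities for each interval, so $G$ has polynomial growth. It is therefore virtually nilpotent \cite{Gro}. Each element of infinite order has an axis, so its powers are undistorted. A finitely generated virtually nilpotent group with no distorted cyclic subgroup is virtually abelian.
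\end{proof}

\end{document}
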